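# The Novikov complex and symplectic disjunction of the zero section

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed connected manifold of dimension at least 9, and move the zero section of $T^*M$ by a symplectic isotopy of flux $\xi$. We prove that the least number of its transverse intersections with the zero section equals the least rank of a complex having the simple homotopy type of the Novikov complex of $\xi$. In particular, disjunction is possible exactly when the Novikov homology and torsion vanish. This answers a question of Sikorav (1986) in the negative: disjunction does not force $M$ to fiber over the circle. On a closed symplectic manifold of dimension at least 10, the same number is realized as a number of fixed points.

**Table of Contents**

1. Introduction and statement of results
2. Morse theory: the results we use
3. Condition $(\mathfrak D)$ and algebraic lemmas
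4. Realization of the descent blocks
5. Handles of low index and change of polarization
6. Proof of the main theorem
7. Proof of the corollaries

## 1. Introduction and statement of results

Subsection 1.1 describes the problem and the idea of the solution. The next two subsections give the definitions needed for the statements in Subsection 1.4.

### 1.1. Introduction

If $M$ fibers over the circle, it carries a closed 1-form without zeros. Translation by this form moves the zero section of $T^*M$ off itself. Sikorav [Si1] posed the converse problem: *if a symplectic isotopy disjoins the zero section from itself, must $M$ fiber over the circle?*

There is also a quantitative question, which for Hamiltonian isotopies goes back to Arnold [Ar]. What is the least number of transverse intersections, and is it the least number of zeros of a Morse form in the class of the flux?

Our normal form for chain complexes takes its shape from a construction in Pajitnov's paper [P]. He cuts $M$ along a level $V$ of a circle-valued Morse function and obtains a finite model for the chain complex of a covering of $M$. Its generators are the critical points and two copies of the cells of $V$. The boundary operator joins the two copies by a block $1-\theta h$, where $h$ is the *homological gradient descent* and $\theta$ is a downward deck transformation. Over the Novikov ring this block is invertible. Eliminating it leaves the Novikov complex, and its determinant gives the zeta function.

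Our proof uses blocks of the same shape, and proceeds in three steps.

* Whenever the Novikov complex has a model of rank $r$, the chain complex over the group ring has a model consisting of $r$ generators and such blocks.
* Away from the extreme degrees, each block is realized by a gradient flow without zeros.
* In the extreme degrees the fundamental group obstructs this realization. However, the index of a Lagrangian intersection depends on the polarization, and a linear shear moves these degrees into the unobstructed range.

### 1.2. Novikov rings, torsion and the number $\mu(M,\xi)$

Let $\xi:G\to\mathbb R$ be a homomorphism. The Novikov ring $\Lambda=\Lambda_\xi$ consists of the sums $\sum n_gg$ with $n_g\in\mathbb Z$ having, for each $c$, finitely many terms with $\xi(g)\ge c$. For $\xi=0$ it is $\mathbb ZG$.

An element or a matrix is *negative* if it is supported in $\{\xi<0\}$. The units $\pm g(1-a)$ with $a$ negative are called *trivial*. The quotient of $K_1(\Lambda)$ by their classes is denoted by $Wh(G,\xi)$.

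All complexes are finitely generated, free and based. The *rank* of a complex is the total number of its basis vectors. A homotopy equivalence of $\Lambda$-complexes is *simple* if its torsion vanishes in $Wh(G,\xi)$.

Let $M$ be a closed connected manifold, $G=\pi_1M$ and $\xi\in H^1(M;\mathbb R)$. Put $\widehat C=\Lambda\otimes_{\mathbb ZG}C_*(\widetilde M)$, where $\widetilde M$ is the universal covering, and
$$\mu(M,\xi)=\min\{\operatorname{rank}E\mid E\text{ is simply homotopy equivalent to }\widehat C\}.$$
Thus $\mu(M,\xi)=0$ means that $\widehat C$ is acyclic with zero torsion. The number $\mu(M,0)$ is the stable Morse number of $M$ (see [EG], [D2]).

### 1.3. Terminology: isotopies and intersections

We write $\Gamma(\omega)\subset T^*M$ for the graph of a closed form $\omega$, and identify $M$ with the zero section. The *flux* of a symplectic isotopy generated by closed forms $\beta_t$ is $\int_0^1[\beta_t]\,dt$.

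Fix $\omega$ in the class $\xi$. The images of $M$ under symplectic isotopies of flux $\xi$ are the submanifolds $\varphi(\Gamma(\omega))$, where $\varphi$ is a compactly supported Hamiltonian diffeomorphism. Let $I(M,\xi)$ be the least cardinality of $\varphi(\Gamma(\omega))\cap M$ among those $\varphi$ for which the intersection is transverse.

### 1.4. Statement of the main theorem

**Theorem.** *Let $M$ be a closed connected manifold of dimension $n\ge9$, and let $\xi\in H^1(M;\mathbb R)$.*

1. *$I(M,\xi)=\mu(M,\xi)$. In particular, the zero section can be disjoined from itself with flux $\xi$ if and only if $\widehat C$ is acyclic and its torsion in $Wh(G,\xi)$ vanishes.*
2. *If $M$ is symplectic, then for every sufficiently small $t>0$ there is a symplectic isotopy of $M$ of flux $t\xi$ whose time-one map has exactly $\mu(M,\xi)$ fixed points, all nondegenerate.*

**Corollary 1.1.** *For every $n\ge9$ there is a closed $n$-manifold which does not fiber over the circle, although the zero section of its cotangent bundle can be disjoined from itself by a symplectic isotopy.*

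Let $\operatorname{Morse}(M)$ be the least number of critical points of a Morse function on $M$. Let $d(G)$ be the least number of generators of $G$.

**Corollary 1.2.** *Let $n\ge9$ and $G=\pi_1M=(A_5)^m$, with $m$ so large that $d(G)\ge4$. Then*
$$I(M,0)\le \operatorname{Morse}(M)-2\,(d(G)-3).$$
*If $M$ is symplectic, the same bound holds for the number of fixed points of some nondegenerate Hamiltonian diffeomorphism of $M$.*

Such symplectic manifolds exist: multiply one of Gompf's 4-manifolds [Go] by $\mathbb CP^3$. Since $d(G)\to\infty$ as $m\to\infty$, Arnold's bound by the Morse number fails by arbitrarily large amounts.

### 1.5. Plan of the paper and remarks on earlier work

Section 2 lists the Morse-theoretic results we quote. Sections 3, 4 and 5 carry out the three steps of Subsection 1.1. Section 6 assembles them, and Section 7 treats the examples.

Lower bounds for $I(M,\xi)$ by generating functions are due to Laudenbach and Sikorav [LS], [Si1], [Si2], and to Eliashberg and Gromov [EG]; see also Damian [D3]. Our inequality $I\ge\mu$ follows their method and holds in every dimension. The new assertion is that it is an equality.

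Positive answers to Sikorav's question have come from fibering theorems, which require finiteness conditions on $\ker\xi$. Such conditions also appear in the realization theorems of Latour [Lat], Pajitnov [P2] and Schütz [Sch]. From these works we borrow the truncation of base changes and the cancellation along short trajectories. A noncommutative version of the model of [P] is in [FR].

Damian used Bestvina–Brady groups to show that vanishing Novikov homology does not imply fibering [D1]. He also used finite perfect groups to separate the Morse number from the stable Morse number [D2]. The groups in Section 7 are chosen following him.

For symplectically aspherical $M$, Dimitroglou Rizell and Golovko [DG] bound the number of nondegenerate Hamiltonian fixed points below by the stable Morse number. Part 2 shows that their bound is always attained in dimensions at least 10.

For $\xi=0$ our claim is the result for all manifolds of these dimensions; we claim no priority for the mere existence of a counterexample to the Morse number bound. We do not decide whether $I=\mu$ in dimensions below 9.

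## 2. Morse theory: the results we use

### 2.1. Tame functions and handle moves

**Definition 2.1.** Let $Y$ be a connected $n$-manifold without boundary, possibly noncompact. A *tame pair* $(f,v)$ consists of a Morse function with finitely many critical points and a complete gradient-like field. We require that $vf$ be bounded below by a positive constant outside a compact set, and that ascending and descending manifolds be transverse. △

Choose lifts of the critical points to $\widetilde Y$ and orientations of their descending manifolds. This gives the Morse complex $C(f)$ over $\mathbb Z\pi_1Y$. A change of basis over a group ring is *simple* if it is a product of elementary matrices and diagonal matrices with entries $\pm g$.

For $n\ge6$ the proof of the $s$-cobordism theorem ([Mi], [Ke]) provides the following moves.

* **(H1)** The critical values can be reassigned arbitrarily, keeping $v$, provided that they increase strictly with the index.
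* **(H2)** For $3\le k\le n-3$, every simple change of basis in $C_k(f)$ is realized by handle slides.
* **(H3)** If all indices lie in $[3,n-3]$, Whitney moves make the number of trajectories in $\widetilde Y$ between critical points of adjacent indices equal to the absolute value of their algebraic number.

The levels used in (H2) and (H3) are connected and have fundamental group $\pi_1Y$, because $Y$ is built from them by handles of index at least 3. Each move takes place near finitely many compact discs and tracks of isotopies. Hence it changes $(f,v)$ only on a compact set.

We also need Morse's cancellation theorem in its local form.

**Theorem 2.2** ([Lau]). *Let $F$ be a Morse function with a gradient-like field. Suppose that exactly one trajectory descends from a critical point $q$ to a critical point $p$, and that it is transverse. Suppose that, for some $\eta>0$, all other trajectories descending from $q$ cross the level $F(p)-\eta$. Let $K$ be the closure of the part of the descending manifold of $q$ in $\{F\ge F(p)-\eta\}$, and assume that $K$ is compact. Then $F$ can be changed inside any neighborhood of $K$ so that $p$ and $q$ disappear and no critical point is created.*

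In [Lau] the manifold is closed. The general case follows by extending the data from a compact neighborhood of $K$ to its double.

### 2.2. Novikov complexes and generating functions

**Theorem 2.3** ([Lat]; for rational classes [P1]). *Let $\omega$ be a Morse form of class $\xi$ on a closed connected manifold, with a transverse gradient-like field. Its Novikov complex, which has one generator of degree $k$ for each zero of index $k$, is simply homotopy equivalent to $\widehat C$.*

**Theorem 2.4** ([LS], [Si2]). *Let $L\subset T^*M$ be Hamiltonian isotopic to the zero section. Then $L$ has a generating function $S:M\times\mathbb R^N\to\mathbb R$ equal to a nondegenerate quadratic form on $\mathbb R^N$ outside a compact set.*

For a closed form $\omega$ on $M$, the zeros of $\omega-dS$ correspond bijectively to the points of $L\cap\Gamma(\omega)$. Nondegenerate zeros correspond to transverse intersections.

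## 3. Condition $(\mathfrak D)$ and algebraic lemmas

### 3.1. The condition

The following definition abstracts the shape of the boundary matrix in §7.3 of [P].

**Definition 3.1.** A $\mathbb ZG$-complex satisfies *condition $(\mathfrak D)$ with remainder $r$* if its basis in each degree $k$ is divided into three parts $B'_k$, $R_k$, $B_k$ such that:

* $B'_{k+1}$ is in bijection with $B_k$;
* the block of the boundary matrix from $B'_{k+1}$ to $B_k$ is $1-A_k$, with $A_k$ negative;
* $\sum_k|R_k|=r$.

The matrices $1-A_k$ are the *descent blocks*. △

A *trivial complex* is a sum of complexes consisting of two generators $x,y$ with $\partial x=y$. We shall use Gaussian elimination: if a block of the boundary matrix is the identity, the complex is simply equivalent to one with the generators of that block removed.

### 3.2. From the Novikov ring to the group ring

Let $C$ be a $\mathbb ZG$-complex in degrees $[0,n]$, $n\ge1$. Assume that $\Lambda\otimes C$ is simply equivalent to a complex $E$ of rank $r$.

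**Lemma 3.2.** *One can choose $E$ in degrees $[0,n]$ without changing its rank.*

*Proof.* Suppose that the lowest degree $m$ of $E$ is negative. Then $\partial:E_{m+1}\to E_m$ is onto; let $\gamma$ be a section. Add the trivial complex $E_m\to E_m$ in degrees $m+2,m+1$. Replace each new basis vector $y$ of degree $m+1$ by $y+\gamma(y)$. These vectors map identically onto the basis of $E_m$, so we can eliminate both sets. The generators of degree $m$ have now been traded for equally many of degree $m+2$.

If the highest degree $m$ exceeds $n$, the identity of $E$ is homotopic to a map vanishing on $E_m$. Thus $\partial|E_m$ is split injective, and the dual operation trades degree $m$ for degree $m-2$. Repeat these operations. □

**Proposition 3.3.** *There is a trivial complex $T$ in degrees $[0,n]$ such that, after simple changes of basis, $C\oplus T$ satisfies $(\mathfrak D)$ with remainder $r$.*

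*Proof.* Take $E$ as in Lemma 3.2. All trivial complexes below lie in degrees $[0,n]$.

*Step 1: an isomorphism.* For $1\le k\le n$ add to $\Lambda\otimes C$ the trivial complex $E_k\to E_k$ in degrees $k,k-1$, and map it to $E$ by $(\mathrm{id},\partial)$. The given equivalence becomes surjective in positive degrees. It is also surjective in degree 0, since it is so on $H_0$.

Its kernel is an acyclic complex of stably free modules. Hence the kernel is contractible, splits off, and is a sum of complexes $Z\xrightarrow{\mathrm{id}}Z$ with $Z$ stably free. After adding more trivial complexes, we obtain an isomorphism
$$\Phi:\Lambda\otimes(C\oplus T)\longrightarrow E\oplus T',\qquad \sum_k(-1)^k[\Phi_k]=0\in Wh(G,\xi),$$
with $T$ and $T'$ trivial.

Enlarge $T$ and $T'$ further. Compose $\Phi$ with automorphisms of $T'$ acting by the same matrix in degrees $k$ and $k-1$. In this way we make $[\Phi_k]=0$ successively for $k=n,\dots,1$. Then $[\Phi_0]=0$ as well.

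*Step 2: removal of the trivial units.* Let $b$ be the given basis of $C\oplus T$, and let $b'$ be the basis pulled back from $E\oplus T'$. After one more stabilization, the transition matrix in each degree is a product of elementary matrices and diagonal matrices of trivial units. Diagonal matrices normalize the set of elementary matrices. Therefore
$$b'=\Delta\Psi b,$$
where $\Delta$ is diagonal with entries $1-a$, $a$ negative, and $\Psi$ is a product of elementary matrices over $\Lambda$ and diagonal matrices with entries $\pm g$.

Let $R$ index the generators of $E$. Let $B'$ and $B$ index the upper and lower generators of $T'$. In the basis $b'$ the blocks from $B'$ to $B$ are identity matrices. In the basis $\Psi b$ they differ from the identity by negative matrices.

*Step 3: truncation.* Give $\Lambda$ the topology in which the elements supported in $\{\xi<-c\}$, $c>0$, form a basis of neighborhoods of 0. The ring operations are continuous, $\mathbb ZG$ is dense, and the negative elements form an open set.

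Approximate each elementary factor of $\Psi$ by an elementary matrix over $\mathbb ZG$. This gives a simple change of basis $\Psi'$ close to $\Psi$, with $\Psi'^{-1}$ close to $\Psi^{-1}$. In the basis $\Psi'b$ of $C\oplus T$, the blocks still differ from the identity by negative matrices. □

## 4. Realization of the descent blocks

The next proposition requires no finiteness property of $\ker\xi$.

**Proposition 4.1.** *Let $(f,v)$ be a tame pair on $Y^n$, $n\ge6$, with all indices in $[3,n-3]$. Let $\omega$ be a closed form of class $\xi$ with $\omega(v)$ bounded. Suppose that, after simple changes of basis, $C(f)$ satisfies $(\mathfrak D)$ with remainder $r$. Then for every sufficiently small $\varepsilon>0$ there is a compactly supported function $u$ such that*
$$df+\varepsilon\omega+du$$
*has exactly $r$ zeros, all nondegenerate.*

*Proof.* Compactly supported changes of $f$ can be absorbed into $u$. Apply (H2) to obtain the required basis, and then apply (H3). By (H1), put the points of $B'_k$, $R_k$, $B_k$ on the levels $3k$, $3k+1$, $3k+2$ respectively.

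Add to $\omega$ the differential of a compactly supported function, so that its primitive $F_0$ on $\widetilde Y$ vanishes near all the chosen lifts $\tilde p$ of critical points. For small $\varepsilon$ we have everywhere
$$|\varepsilon\,\omega(v)|\le\tfrac1{10}\,vf. \tag{1}$$
So $v$ is gradient-like for $F=f+\varepsilon F_0$ on $\widetilde Y$, and $F(g\tilde p)=f(p)+\varepsilon\xi(g)$. Choose $0<\eta<1/10$ such that $\varepsilon\xi(g)<-\eta$ for the finitely many $g$ occurring in the matrices $A_k$.

Let $q\in B'_{k+1}$ correspond to $p\in B_k$, so that $F(\tilde q)-F(\tilde p)=1$. By (H3), a trajectory descending from $\tilde q$ is of one of three kinds.

* It is the unique trajectory from $\tilde q$ to $\tilde p$.
* It ends at $g\tilde p'$, where $p'\in B_k$ and $g$ occurs in $A_k$. There $F<F(\tilde p)-\eta$.
* It reaches the level $f=f(q)-3/2$. By (1), $F$ has then dropped by at least $27/20>1+\eta$.

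Thus all trajectories except the first cross the level $F(\tilde p)-\eta$. Above this level, trajectories from $\tilde q$ can break only at $\tilde p$. By tameness, the set $K_q$ of Theorem 2.2 is compact. It lies in the union of the descending manifolds of $\tilde q$ and $\tilde p$.

Descending manifolds of distinct critical points in $\widetilde Y$ are disjoint. Hence the finitely many sets $K_q$ project injectively to disjoint subsets of $Y$, and so do small neighborhoods of them. Apply Theorem 2.2 in these neighborhoods and push the changes down to $Y$. Only the zeros in the sets $R_k$ remain. □

## 5. Handles of low index and change of polarization

From now on $s(y)=|y|^2/2$ for $y\in\mathbb R^j$.

### 5.1. Splitting off a disc

**Lemma 5.1.** *Let $U$ be a compact $n$-dimensional handlebody with handles of index at most 3, and let $3\le j\le n-6$. Then $U\cong P_0\times D^j$, with rounded corners, for a handlebody $P_0$. The handle decomposition of $U$ is the product one, up to isotopy of the attaching maps.*

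*Proof.* Put $m=n-j\ge6$. Suppose that the union of the handles of index less than $k\le3$ has been written as $X\times D^j$. We attach all the $k$-handles at once.

The dual handle decompositions show that the inclusions of $\partial X\times\{0\}$ and of $\partial(X\times D^j)$ into $X\times D^j$ induce isomorphisms on $\pi_i$ for $i\le2$. So the attaching spheres can be homotoped into $\partial X\times\{0\}$. Their dimension is at most 2 and $\dim\partial X\ge5$, so they can be made disjointly embedded there. Since $\dim\partial(X\times D^j)\ge8$, the homotopy can be replaced by an isotopy.

Their normal bundles in $\partial X$ have rank $m-k\ge3$. The space $O(m-k+j)/O(m-k)$ is therefore 2-connected. Hence each framing is homotopic to a framing in $\partial X$ followed by the standard frame of $\mathbb R^j$. The new handles are then products with $D^j$. □

Add a cylindrical end to $P_0$ and call the result $P$. The handles give a tame function $f_P$, equal to the cylinder coordinate on the end. For all large $c$,
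$$U\cong\{f_P+s\le c\}\subset P\times\mathbb R^j. \tag{2}$$
The gradient flow identifies these sets for different $c$.

The functions $f_P+s$ and $f_P-s$ are tame, with product gradients. Their Morse complexes agree up to signs of generators and a shift of degrees by $j$. The indices of $f_P-s$ lie in $[j,j+3]\subset[3,n-3]$.

### 5.2. The shear

**Lemma 5.2.** *Let $\alpha$ be a closed form on a manifold $P$, and let $u$ be a compactly supported function on $P\times\mathbb R^j$. For either choice of sign there is a compactly supported Hamiltonian diffeomorphism $\varphi$ of $T^*(P\times\mathbb R^j)$ with the following property. The submanifold $\varphi(\Gamma(\alpha\pm ds))$ meets the zero section exactly at the zeros of $\alpha\mp ds+du$, and transversally at the nondegenerate ones.*

*Proof.* Let $(y,y^*)$ be the coordinates on $T^*\mathbb R^j$. Let $\Sigma$ be the product of the identity of $T^*P$ with
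$$(y,y^*)\longmapsto(y\mp2y^*,\,y^*).$$
This symplectomorphism fixes the zero section pointwise. It takes $\{y^*=\pm y\}$ to $\{y^*=\mp y\}$, and so takes $\Gamma(\alpha\pm ds)$ to $\Gamma(\alpha\mp ds)$.

The graphs $\Gamma(\alpha\mp ds+t\,du)$, $0\le t\le1$, differ only within a compact set. Cutting off the pullback of $u$ far out in the fibers gives a compactly supported Hamiltonian isotopy inducing this family. Let $\psi$ be its time-one map, and put $\varphi=\Sigma^{-1}\psi\Sigma$. □

### 5.3. Gluing along a level

**Lemma 5.3.** *Let $V$ be a closed manifold. Let $\beta_-$ and $\beta_+$ be closed forms on $V\times(-1,0]$ and $V\times[1,2)$, representing the same class of $V$ and positive on $\partial_t$. Then they extend to a closed form on $V\times(-1,2)$ without zeros.*

*Proof.* Write $\beta_\pm=\beta+dF_\pm$, with $\beta$ pulled back from $V$. Then $\partial_tF_\pm>0$. Add a large constant to $F_+$, and join $F_-$ to $F_+$ by a function with positive $t$-derivative. □

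## 6. Proof of the main theorem

### 6.1. The inequality $I\ge\mu$

Choose a Morse form $\omega$ of class $\xi$. Suppose that $\varphi(\Gamma(\omega))$ meets $M$ transversally in $r$ points. Applying Theorem 2.4 to $\varphi^{-1}(M)$ gives a Morse form
$$\omega+dQ+du\quad\text{on }M\times\mathbb R^N$$
with $r$ zeros, where $Q$ is a nondegenerate quadratic form and $u$ has compact support. We compactify in order to use Theorem 2.3.

Add squares of new variables so that $Q$ has $a$ negative and $b$ positive squares, with $a>n+N+1$ and $b>a+n+N+1$. Cut off $u$ slowly and far out in the new variables. This creates no zeros, since the derivative of $Q$ in those variables dominates there. The $r$ zeros now have indices in $[a-N,\,a+n+N]$.

Let $O=M\times O_a\times O_b$ contain the support of $u$, where $O_a\subset\mathbb R^a$ and $O_b\subset\mathbb R^b$ are open balls. Extend the negative part of $Q$ from $O_a$ to the sphere $S^a$ with one more critical point, a minimum $x_a$. Extend the positive part from $O_b$ to $S^b$ with one more critical point, a maximum $x_b$. We obtain a Morse form on $M\times S^a\times S^b$. Its zeros are the $r$ given ones and three copies of the zeros of $\omega$, with indices shifted by $0$, $b$ and $a+b$.

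Choose a gradient equal to a product of transverse gradients outside $O$. Trajectories avoiding $O$ are transverse, and a generic choice inside $O$ makes the others transverse too.

For the descending flow, $M\times\{x_a\}\times S^b$ is attracting and $M\times S^a\times\{x_b\}$ is repelling. Both avoid $O$, and each of the three extra copies of $M$ lies in one of them. Hence a trajectory joining two zeros in one such copy stays in that copy.

The four ranges of indices are separated by gaps, so the Novikov complex is a direct sum
$$E^{0}\oplus E^{a}\oplus E^{b}\oplus E^{a+b}.$$
Here $E^a$ has rank $r$, and the other summands are shifted Novikov complexes of $\omega$. By Theorem 2.3 there is a simple equivalence from this sum to the corresponding sum of shifts $\widehat C[i]$. For degree reasons it is a sum of equivalences $\psi_i:E^i\to\widehat C[i]$, and $\sum_i\tau(\psi_i)=0$.

The torsions of self-equivalences of $\widehat C[i]$ form a subgroup $H\subset Wh(G,\xi)$ independent of $i$. For $i\ne a$, Theorem 2.3 applied to $M$ provides a simple equivalence $E^i\to\widehat C[i]$. Therefore $\tau(\psi_i)\in H$ for these $i$, and hence $\tau(\psi_a)\in H$. Composing $\psi_a$ with a suitable self-equivalence makes it simple. Thus $r\ge\mu(M,\xi)$. □

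### 6.2. Cutting $M$ into three pieces

Write $\mu=\mu(M,\xi)$, and fix $j$ with $3\le j\le n-6$. Take an ordered Morse function $f$ on $M$ and apply Proposition 3.3 to $C(f)$ with $r=\mu$.

Introduce cancelling pairs of critical points corresponding to $T$. The new Morse complex is $C(f)\oplus T$ up to simple changes of basis. So it satisfies $(\mathfrak D)$ with remainder $\mu$ after simple changes of basis. Realize these changes in degrees $3$ and $n-3$ by (H2).

Using (H1), cut $M$ along two regular levels:
$$M=U_-\cup W\cup U_+.$$
Here $U_-$ contains $B'_3$ and the points of index at most 2. Similarly, $U_+$ contains $B_{n-3}$ and the points of index at least $n-2$.

All three pieces are connected and have fundamental group $G$. No descent block is separated by a cut. Thus, after simple changes of basis, the Morse complexes of the pieces satisfy $(\mathfrak D)$ with remainders $r_-,r_0,r_+$, where
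$$r_-+r_0+r_+=\mu.$$

On each manifold with cylindrical ends below, represent $\xi$ by a form pulled back from the cross-section on the ends. Fix one $\varepsilon>0$ small enough for the following three applications of Proposition 4.1.

**The middle piece.** Add cylindrical ends to $W$. All indices lie in $[3,n-3]$. We obtain a Morse form $\theta_0$ of class $\varepsilon\xi$ with $r_0$ zeros, positive on the gradient outside a compact set.

**The lower piece.** Write $U_-$ as in (2). Let $\omega_P$ represent $\xi$ on $P$, and put $\alpha=df_P+\varepsilon\omega_P$. Apply Proposition 4.1 to $f_P-s$. It gives a compactly supported $u$ such that
$$\alpha-ds+du\quad\text{has exactly }r_-\text{ zeros, all nondegenerate}. \tag{3}$$
On the lower piece itself we use the form $\theta_-=\alpha+ds$.

**The upper piece.** Apply Lemma 5.1 to $U_+$ turned upside down. Its function is modelled by $-f_{P'}-s$ on some $P'\times\mathbb R^j$. The function $-f_{P'}+s$ has the same complex up to signs and a shift, and its indices lie in $[n-j-3,\,n-j]\subset[3,n-3]$. Put $\alpha'=-df_{P'}+\varepsilon\omega_{P'}$. We obtain a compactly supported $u'$ such that $\alpha'+ds+du'$ is a Morse form with $r_+$ zeros. On the upper piece we use $\theta_+=\alpha'-ds$.

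Truncate the three open manifolds at distant levels of their functions. Near these levels the forms $\theta_-,\theta_0,\theta_+$ are positive on the gradients. Lemma 5.3 joins them, through two collars without zeros, into a closed form $\theta$ on $M$. Its class is $\varepsilon\xi$, since $H^1(M;\mathbb R)\to H^1(W;\mathbb R)$ is injective.

The truncation levels can be as distant as we wish. So the lower and upper pieces can contain any prescribed compact subsets of $P\times\mathbb R^j$ and $P'\times\mathbb R^j$.

### 6.3. The inequality $I\le\mu$

Take $j=3$. Lemma 5.2, applied to $(\alpha,u)$ and $(\alpha',u')$, gives two compactly supported Hamiltonian isotopies with time-one maps $\varphi_-$ and $\varphi_+$. Choose the truncations so that their supports lie over the interiors of the lower and upper pieces. Extend them by the identity to $T^*M$.

Then $\varphi_-\varphi_+(\Gamma(\theta))$ meets $M$ transversally in $r_-+r_0+r_+=\mu$ points. Multiplication of the fibers by $1/\varepsilon$ preserves the zero section and normalizes the group of compactly supported Hamiltonian diffeomorphisms. It changes the class $\varepsilon\xi$ to $\xi$. This proves part 1. □

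### 6.4. Fixed points

Let $\Omega$ be the symplectic form. Now $n\ge10$, so we may take $j=4$ and identify $\mathbb R^4=\mathbb C^2$. A full turn in $\mathbb C^2$ will play the role of the shear. We describe the construction in the lower piece. In the upper piece the signs of all rotations are reversed.

Choose compact sublevel sets $P_1\subset\operatorname{Int}P_2$ of $f_P$ and a number $s_0$. We require that the zeros of $\alpha$ lie in $\operatorname{Int}P_1$ and that
$$\operatorname{supp}u\subset \operatorname{Int}P_1\times\{s\le s_0\}.$$

**Lemma 6.1.** *After an isotopy in $\operatorname{Int}U_-$, the submanifold $P_2\times\{0\}$ is symplectic and has a tube $P_2\times B(\rho)$ on which $\Omega$ is the product form.*

*Proof.* We use Gromov's approximation theorem [EM, §4.4]. It says that a homotopy of the tangent planes of a submanifold can be approximated by the tangent planes of an isotopy, near a small perturbation of any polyhedron of positive codimension in that submanifold.

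The manifold $P_2$ compresses by isotopy into any neighborhood of a spine of dimension at most 3. Choose a compatible almost complex structure on $M$. The Stiefel manifolds of unitary 2-frames in $\mathbb C^{n/2}$ and of real 4-frames in $\mathbb R^n$ are both at least 5-connected. Therefore the normal framing of $P_2$ is homotopic to the real frame underlying a unitary 2-frame.

Taking orthogonal complements gives a homotopy of the tangent planes to complex planes with trivial complex normal bundle. The approximation theorem yields an isotopic symplectic submanifold with trivial symplectic normal bundle. The symplectic neighborhood theorem gives the tube. □

The lower piece can contain $P_2\times B(R)$ for any $R$. Tubular neighborhoods are unique up to isotopy, rescaling and orthogonal bundle maps. Hence, for every $A>0$, we may arrange that
$$\theta=\alpha+A\,ds\quad\text{on the symplectic tube }P_2\times B(\rho).$$
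The tube does not depend on $A$.

Write $\Phi(\beta)$ for the time-one map of the field dual to a closed form $\beta$. Our convention is that $ds$ generates the rotation $z\mapsto e^{it}z$. For a sufficiently $C^1$-small field, the fixed points of the time-one map are its zeros [Y], and nondegenerate zeros are nondegenerate fixed points.

*The inner model.* For $0<\delta\le\kappa$ put
$$\beta_0=\delta\alpha-\kappa\,ds,\qquad u_\delta(x,z)=\delta\,u\bigl(x,\sqrt{\kappa/\delta}\,z\bigr),\qquad\beta_1=\beta_0+du_\delta .$$
The form $\beta_1$ is a rescaling of (3). Its $C^1$ norm on the tube is $O(\kappa)$, uniformly in $\delta\le\kappa$. Fix $\kappa<1$ so small that the preceding remark applies to $\beta_1$.

Set $s_1=2s_0\delta/\kappa$ and $s_2=\rho^2/4$. Next fix $A>4\pi s_0/(\kappa s_2)$, so that $2\pi s_1<\delta As_2$, and fix the corresponding $\theta$. Finally let $\delta$ be sufficiently small.

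*The twist.* By the last inequality there is a smooth function $\lambda$ on $[0,\infty)$ with
$$0<\lambda'<2\pi,\qquad \lambda(s)=(2\pi-\kappa)s\ \text{ for }s\le s_1,\qquad\lambda(s)=\delta As\ \text{ for }s\ge s_2 .$$
Let $\chi:P_2\to[0,1]$ equal 1 near $P_1$ and 0 near $\partial P_2$. Put
$$w=\chi(x)\bigl(\lambda(s)-\delta As\bigr),\qquad\theta'=\delta\theta+dw .$$

In the tube, the flow of $\theta'$ preserves $s$ and moves $x$ with speed $O(\delta)$. So a trajectory of duration 1 which meets $\operatorname{supp}w$ stays in the tube. It rotates $z$ with angular velocity
$$\chi\lambda'+(1-\chi)\delta A\in(0,2\pi).$$
It therefore cannot close up if $z\ne0$. On $\{z=0\}$, and outside $\operatorname{supp}w$, the field is that of the $C^1$-small form $\delta\theta$. Thus the fixed points of $\Phi(\theta')$ are exactly the zeros of $\theta$.

*The replacement.* Put $Z=\operatorname{Int}P_1\times\{s<s_1\}$. This set contains the zeros of $\theta$ in the lower piece and all the zeros of $\beta_1$. Along trajectories of duration 1 starting in $Z$ we have $\theta'=\beta_0+2\pi\,ds$. Hence $\Phi(\theta')=\Phi(\beta_0)$ on $Z$.

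The map $\Psi=\Phi(\beta_0)^{-1}\Phi(\beta_1)$ is generated by the pullbacks of $u_\delta$ under the flow of $\beta_0$. It is therefore Hamiltonian, with compact support in $Z$. The composition $\Phi(\theta')\Psi$ equals $\Phi(\beta_1)$ on $Z$ and $\Phi(\theta')$ elsewhere. By (3), it has exactly $r_-$ fixed points in the lower piece, all nondegenerate.

Perform this construction in both tubes with the same $\delta$. The resulting map has $r_-+r_0+r_+=\mu$ fixed points, all nondegenerate. It is the endpoint of an isotopy of flux $\delta\varepsilon\xi$. Since $\delta$ is any sufficiently small positive number, part 2 follows. □

## 7. Proof of the corollaries

### 7.1. Disjunction without a fibration

Let $L$ be a finite 2-dimensional flag complex which is acyclic but not simply connected. For example, take a flag triangulation of the presentation complex of $\langle a,b\mid a^5=b^3=(ab)^2\rangle$. Let $G$ have one generator $t_v$ for each vertex of $L$, with the relations that adjacent generators commute. Choose $\xi$ with $\xi(t_v)\ne0$ for all $v$.

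The group $G$ is the fundamental group of the 3-dimensional union of tori $X$ known as the Salvetti complex. This has a cell $e_\sigma$ for each simplex $\sigma$ of $L$, including the empty one. For $\sigma=\{v_0,\dots,v_k\}$ we have, in $\widetilde X$,
$$\partial e_\sigma=\sum_i(-1)^i(t_{v_i}-1)\,e_{\sigma\setminus v_i}.$$

Each $t_v-1$ is a trivial unit of $\Lambda_\xi$. In the basis
$$e'_\sigma=\prod_{v\in\sigma}(t_v-1)^{-1}e_\sigma$$
the boundary operator is that of the augmented simplicial chain complex of $L$. This complex is acyclic over $\mathbb Z$. So $\Lambda_\xi\otimes C_*(\widetilde X)$ is acyclic with zero torsion. The same calculation applies to $-\xi$.

Let $U$ be a smooth regular neighborhood of $X$ in $\mathbb R^n$, and let $M$ be its double. Then $\pi_1M=G$, and there is a based exact sequence
$$0\to C_*(\widetilde U)\to C_*(\widetilde M)\to C_*(\widetilde U,\partial\widetilde U)\to0 .$$
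The first term is simply equivalent to $C_*(\widetilde X)$. By Poincaré duality, the third is simply equivalent to its dual. The involution $g\mapsto g^{-1}$ exchanges $\Lambda_\xi$ with $\Lambda_{-\xi}$ and preserves trivial units. Hence both outer terms become acyclic with zero torsion over $\Lambda_\xi$. Thus $\mu(M,\xi)=0$, and the main theorem disjoins the zero section.

Suppose that $M$ fibers over the circle. Perturb the corresponding nonsingular closed form so that its periods are rational and nonzero on every $t_v$. As in [Ti], it defines another fibration. The kernel of its class is then finitely presented.

But the kernel of a homomorphism $G\to\mathbb Z$ which is nonzero on all the $t_v$ is finitely presented only if $L$ is simply connected ([BB]; for arbitrary nonzero values, [MMV]). This contradiction proves Corollary 1.1. □

### 7.2. Fewer points than the Morse number

Let $G=(A_5)^m$. We use two algebraic results.

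* The augmentation ideal of $\mathbb ZG$ is generated by two elements as a left module [CGK].
* Suppose that a $\mathbb ZG$-module can be generated by $k$ elements, with $G$ finite. Then any longer finite generating family can be changed by elementary operations so that its first $k+1$ members generate [EE, Theorem B].

A Morse function with $\operatorname{Morse}(M)$ critical points has a single minimum. Let $C$ be its complex and $c_i$ the rank of $C_i$. Then $c_1\ge d(G)$, and $\partial C_1$ is the augmentation ideal.

Suppose that $c_1\ge4$. By the two results above, after elementary operations some basis vector $e$ of $C_1$ is a cycle. It is a boundary, since $H_1(\widetilde M)=0$. So the $e$-coordinate of $\partial:C_2\to C_1$ maps onto $\mathbb ZG$.

The group $\ker(\partial|C_1)$ has $\mathbb Z$-rank $(c_1-1)|G|+1$, so $c_2\ge c_1\ge4$. Apply the second result to the module $\mathbb ZG$. After elementary operations, the $e$-coordinates of the boundaries of the first two basis vectors generate $\mathbb ZG$. Further operations make that of the third equal to 1.

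Gaussian elimination now lowers both $c_1$ and $c_2$ by one. Repeating until $c_1=3$ gives
$$\mu(M,0)\le\operatorname{Morse}(M)-2\,(d(G)-3).$$
Corollary 1.2 follows from the main theorem with $\xi=0$. In that case all the closed forms in Subsection 6.4 are exact, so the isotopy is Hamiltonian. □

## References

[Ar] V. I. Arnold, *Mathematical Methods of Classical Mechanics*, Springer, 1978, Appendix 9.

[BB] M. Bestvina, N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997).

[CGK] J. Cossey, K. Gruenberg, L. Kovács, *The presentation rank of a direct product of finite groups*, J. Algebra 28 (1974).

[D1] M. Damian, *Formes fermées non singulières et propriétés de finitude des groupes*, Ann. Sci. École Norm. Sup. 33 (2000).

[D2] M. Damian, *On the stable Morse number of a closed manifold*, Bull. London Math. Soc. 34 (2002).

[D3] M. Damian, *Constraints on exact Lagrangians in cotangent bundles of manifolds fibered over the circle*, Comment. Math. Helv. 84 (2009).

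[DG] G. Dimitroglou Rizell, R. Golovko, *The number of Hamiltonian fixed points on symplectically aspherical manifolds*, Proc. Gökova Geometry-Topology Conference 2016.

[EE] D. Eisenbud, E. G. Evans, *Generating modules efficiently: theorems from algebraic K-theory*, J. Algebra 27 (1973).

[EG] Y. Eliashberg, M. Gromov, *Lagrangian intersection theory: finite-dimensional approach*, Amer. Math. Soc. Transl. (2) 186 (1998).

[EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, Amer. Math. Soc., 2002.

[FR] M. Farber, A. Ranicki, *The Morse–Novikov theory of circle-valued functions and noncommutative localization*, Proc. Steklov Inst. Math. 225 (1999).

[Go] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[Ke] M. Kervaire, *Le théorème de Barden–Mazur–Stallings*, Comment. Math. Helv. 40 (1965).

[Lat] F. Latour, *Existence de 1-formes fermées non singulières dans une classe de cohomologie de de Rham*, Publ. Math. IHÉS 80 (1994).

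[Lau] F. Laudenbach, *A proof of Morse's theorem about the cancellation of critical points*, C. R. Math. Acad. Sci. Paris 351 (2013).

[LS] F. Laudenbach, J.-C. Sikorav, *Persistance d'intersection avec la section nulle au cours d'une isotopie hamiltonienne dans un fibré cotangent*, Invent. Math. 82 (1985).

[MMV] J. Meier, H. Meinert, L. VanWyk, *Higher generation subgroup sets and the Σ-invariants of graph groups*, Comment. Math. Helv. 73 (1998).

[Mi] J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton Univ. Press, 1965.

[P] A. V. Pajitnov, *Simple homotopy type of the Novikov complex and Lefschetz ζ-function of the gradient flow*, arXiv:dg-ga/9706014.

[P1] A. V. Pajitnov, *On the Novikov complex for rational Morse forms*, Ann. Fac. Sci. Toulouse 4 (1995).

[P2] A. V. Pajitnov, *Surgery on the Novikov complex*, K-Theory 10 (1996).

[Sch] D. Schütz, *Controlled connectivity of closed 1-forms*, Algebr. Geom. Topol. 2 (2002).

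[Si1] J.-C. Sikorav, *Un problème de disjonction par isotopie symplectique dans un fibré cotangent*, Ann. Sci. École Norm. Sup. 19 (1986).

[Si2] J.-C. Sikorav, *Problèmes d'intersections et de points fixes en géométrie hamiltonienne*, Comment. Math. Helv. 62 (1987).

[Ti] D. Tischler, *On fibering certain foliated manifolds over $S^1$*, Topology 9 (1970).

[Y] J. Yorke, *Periods of periodic solutions and the Lipschitz constant*, Proc. Amer. Math. Soc. 22 (1969).
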